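\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Pp{{\mathcal P}}
\def\Oo{{\mathcal O}}
\def\Gg{{\mathcal G}}
\def\Hh{{\mathcal H}}
\def\DD{{\mathbb D}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\Pf{\operatorname{Pf}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\zd{{\det}_{\zeta}}
\def\fd{{\det}_{F}}
\def\ov{\overline}
\def\f{\varphi}
\def\w{\wedge}

\begin{document}

\title[Sewing of the $\zeta$-determinant and chiral fermions]
{Sewing of the $\zeta$-determinant and the Existence of Chiral Fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and Statement of the Results}

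Let $M$ be a closed Riemannian spin manifold of dimension $d\ge 2$,
carrying a principal bundle with a fixed compact structure group $G$
and a connection on this bundle. From now on the word \emph{manifold}
includes all these data, and isomorphisms preserve them. A unitary
representation $\rho$ of $G$ gives a twisted Dirac operator $D_\rho$.
We study the determinant of an operator
$P:C^\infty(M,E)\to C^\infty(M,F)$ in two cases.

In the \emph{self-adjoint case}, $P=D_\rho+m$ with $m\in\mathbb R$.
The $\zeta$-determinant is
\begin{equation}\label{e:det}
\zd P=e^{\frac{i\pi}{2}(\zeta_{P^2}(0)-\eta_P(0))}\,(\zd P^2)^{1/2},
\qquad \zd P^2=e^{-\zeta'_{P^2}(0)} ,
\end{equation}
if $P$ is invertible, and it is $0$ otherwise. In the \emph{chiral
case}, $d$ is even and
\[
P=D^+_{\rho_+}\oplus D^-_{\rho_-}
\]
for two representations $\rho_\pm$. Here $E\ne F$, and the spectrum
defines only the modulus $\zd(P^*P)^{1/2}$ of the determinant.

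Suppose that a hypersurface $Y$ divides $M$ into two parts. The
determinant is not local, so one asks what each part has to remember
in order to reproduce it. Park and Wojciechowski \cite{PW} stretched a
product neck around $Y$. They found that, in the limit, the ratio of
$\zd D^2$ to the determinants of two boundary problems is governed by
scattering matrices. Loya and Park \cite{LP} obtained an exact formula
in terms of Cauchy data spaces, again for a product neck. For local
boundary conditions there are the formulas of Forman \cite{Fo} and
Burghelea, Friedlander and Kappeler \cite{BFK}. Behind such formulas
stands the \emph{sewing law} of quantum field theory, formulated by
Segal \cite{Se}: each part should determine a vector in a space which
depends only on $Y$, and the determinant should be the pairing of the
two vectors. In this paper we prove the sewing law in every dimension,
for the complex determinant, without product structures, and for
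chiral operators.

We state the law for germs, following Kontsevich and Segal \cite{KS}.
A \emph{germ} $Y$ is a closed cooriented hypersurface together with a
germ of a manifold around it. Reversing the coorientation gives the
germ $\ov Y$. A compact manifold $X$ always comes with a germ of an
extension across its boundary, so that $\partial X$ is a germ,
cooriented outwards. We call $Y$ \emph{bounding} if $Y=\partial X$ for
some $X$. This means that its class in
$\Omega^{\rm Spin}_{d-1}(BG)$ vanishes, and then $\ov Y$ is bounding
too. The bounding germs are exactly those which divide closed
manifolds into two parts.

A \emph{Segal theory} consists of the following data, natural with
respect to isomorphisms.
\begin{enumerate}
\item[(S1)] For every bounding germ $Y$, a $\mathbb Z_2$-graded Hilbert
space $\Hh(Y)$, with norm given up to equivalence, and an even perfect
pairing of $\Hh(Y)$ with $\Hh(\ov Y)$. We require
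$\Hh(\emptyset)=\mathbb C$ and associative isomorphisms
$\Hh(Y\sqcup Y')\cong\Hh(Y)\widehat\otimes\Hh(Y')$ which respect the
pairings. These isomorphisms and the pairings are graded symmetric.
\item[(S2)] For every compact $X$, an even vector
$\Psi(X)\in\Hh(\partial X)$, such that
$\Psi(X\sqcup X')=\Psi(X)\otimes\Psi(X')$.
\end{enumerate}
These data have to satisfy the sewing law.
\begin{enumerate}
\item[(S3)] If $\partial X=Y_0\sqcup Y$ and
$\partial X'=\ov Y\sqcup Y_1$, with $Y_0,Y,Y_1$ bounding, then
$\Psi(X\cup_YX')$ is the contraction of $\Psi(X)\otimes\Psi(X')$ along
$Y$.
\end{enumerate}
A bordism from $Y_0$ to $Y_1$ then gives a Hilbert--Schmidt operator
$\Hh(Y_0)\to\Hh(Y_1)$, and we get a symmetric monoidal functor on the
bordism category of bounding germs. The operators are of trace class,
because we can split a collar off any bordism. Applying (S3) to two
parallel cuts at once shows that gluing the two ends of a bordism
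corresponds to the graded trace. For closed $M$, the number $\Psi(M)$
is the \emph{partition function}.

For $d=2$ the conformal free fermion goes back to Segal \cite{Se}, and
Tener \cite{Te} gave a complete construction. In higher dimensions,
Mickelsson and Scott \cite{MS} attached Fock spaces to hypersurfaces
and obtained a functor up to scalars. Ludewig and Roos \cite{LR}
constructed the twist, or anomaly theory, to which the fermion should
be attached. Kandel \cite{Ka} treated the scalar field with product
collars. For fermions, what was missing is a coherent choice of the
scalars, and its identification with the $\zeta$-determinant. Our first
result supplies both.

\begin{thm}\label{t:A}
In the self-adjoint case there is a Segal theory whose partition
function is $\Psi(M)=\zd P$.
\end{thm}

In the chiral case there is an obstruction. Let $W$ be a manifold of
dimension $d+1$, and put
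$\DD=D_{\rho_+}\oplus(-D_{\rho_-})$ on $W$. We write
\[
\xi(W)=\tfrac12\big(\eta(\DD)+\dim\ker\DD\big).
\]
If $W$ has a boundary $M$, we assume that it is a product near $M$ and
that $P$ is invertible on $M$, and we attach a half-infinite cylinder.
By \cite{Mu}, this gives the invariant of the Atiyah--Patodi--Singer
problem \cite{APS}. The \emph{anomaly} is the function
$e^{2\pi i\xi(W)}$ on closed $W$. On mapping tori it is Witten's global
anomaly \cite{Wi,BF}. Building on the theorem of Dai and Freed
\cite{DF}, Witten and Yonekura \cite{Wi2,WY} proposed formula
\eqref{e:WY} below for the chiral determinant. That the vanishing of
the anomaly suffices for the existence of a local quantum field theory
is a basic working hypothesis in physics. To our knowledge it has not
been proved for $d>2$. The following theorem, which is the main result
of the paper, proves it in the form of Segal's axioms.

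\begin{thm}\label{t:B}
In the chiral case, assume that $\xi(W)\in\mathbb Z$ for every closed
$W$. Then there is a Segal theory with the following partition
function. If $P$ is not invertible, then $\Psi(M)=0$. If $P$ is
invertible, then $|\Psi(M)|=\zd(P^*P)^{1/2}$, and
\begin{equation}\label{e:WY}
\Psi(M)=\zd(P^*P)^{1/2}\,e^{-2\pi i\,\xi(W)}
\qquad\text{whenever } M=\partial W .
\end{equation}
\end{thm}

The hypothesis is necessary for \eqref{e:WY}, as one sees by taking
$M=\emptyset$. In both theorems $\Hh(Y)$ is a fermionic Fock space of
Cauchy data. The vector $\Psi(X)$ is annihilated by the boundary values
of the solutions of $P$ and of its transpose, and it depends
continuously on the metric and the connection in the interior of $X$.

\begin{rem}
The metric and the connection are backgrounds, and we do not integrate
over them. We do not discuss reflection positivity, and we attach no
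space to a germ which does not bound. The last restriction is empty if
$\Omega^{\rm Spin}_{d-1}(BG)=0$, for instance if $d=4$ and $G$ is
connected and simply connected. In particular, Theorem \ref{t:B} gives
the fermions of the Standard Model on all four-dimensional spin
bordisms (Corollary \ref{c:SM}).
\end{rem}

The proof separates algebra from analysis. The Dirac equation alone
gives the sewing law up to a scalar. To compute the scalar, we take two
copies of the neck and rotate them into each other, which deforms one
way of gluing four pieces into the other. Deformations of this kind
were used by Vishik \cite{Vi}, Bunke \cite{Bu}, and Br\"uning and Lesch
\cite{BL}. The generator of the rotation is off-diagonal, so no local
term appears. For the chiral phase we perform the same rotation one
dimension higher, along a noncompact hypersurface. It is then the
boundary term in the variation of the $\eta$-invariant which produces
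the phase of the Fock space pairing.

In Section \ref{two} we describe the determinant line by correlation
functions. Section \ref{three} contains the variation formulas, and in
Section \ref{four} we use them to choose a vector in the determinant
line of every closed manifold. The Fock spaces are introduced in
Section \ref{five}. In Section \ref{six} we prove the sewing formula
and the two theorems. Section \ref{seven} treats the Standard Model.

\section{Determinant lines and correlation functions}\label{two}

We describe the determinant line as the space of solutions of the
Schwinger--Dyson equation, a point of view familiar from \cite{CG}. It
takes care of zero modes, of the index and of all signs at once. In
this section $M$ is closed and \emph{the index of $P$ is even}. This is
clear in the self-adjoint case. In the chiral case it follows from the
hypothesis of Theorem \ref{t:B}. Indeed, on $S^1\times M$ with the
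periodic spin structure the spectrum of $\DD$ is symmetric, and
$\dim\ker\DD=\dim\ker P+\dim\operatorname{coker}P$.

Put $S=E\oplus F^\vee$ and $\Pp=P\oplus(-P^t)$, where $P^t$ is the
transpose. Sections of $S$ are called \emph{fields}. Elements of
$\Oo(M)=L^2(M,S^\vee)$ are called \emph{sources}, and
$\langle f,\f\rangle$ is the bilinear pairing of a source with a field.
The operator $\Pp$ maps fields to sources, it is skew with respect to
this pairing, and its kernel has even dimension. It has the weak unique
continuation property \cite[Ch.~8]{BW}.

A \emph{form} is a linear functional on the algebraic exterior algebra
$\Lambda\Oo(M)$. Every field is a form of degree one. We denote
contractions by $\iota$. Let $\Pf(M)$ be the space of forms $Z$ such
that
\begin{equation}\label{e:SD}
\iota_{\Pp\f}Z=\f\w Z\qquad\text{for all }\f\in H^1(M,S).
\end{equation}
In other words, $Z(\Pp\f\w o)=Z(\iota_\f o)$ for all
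$o\in\Lambda\Oo(M)$.

An \emph{insertion} is an element $K\in\Lambda^2\Oo(M)$ built from
smooth sources. We write
\[
\Pp_K\f=\Pp\f-\iota_\f K,\qquad Z_K=Z(e^K\w\cdot\,),\qquad Z[K]=Z(e^K).
\]
Since $\iota_\f e^K=\iota_\f K\w e^K$, the map $Z\mapsto Z_K$ is a
bijection from $\Pf(M)$ onto the solutions of \eqref{e:SD} for
$\Pp_K$. We call $K$ \emph{neutral} if $K=\sum f_i\w g_i$, with
sections $f_i$ of $F$ and $g_i$ of $E^\vee$. We then identify $K$ with
the operator $\sum f_i\otimes g_i$, and $\Pp_K$ is the operator
associated with $P+K$. If $\Pp_K$ is invertible, we identify its
inverse $\Gg$ with the $2$-form given by $\iota_f\Gg=\Pp_K^{-1}f$.

\begin{lem}\label{l:line}
{\rm(a)} Suppose that no nonzero element of $\ker\Pp_{K}$ vanishes on
the open set $U$. Then $\Pp_{K+K'}$ is invertible for some $K'$
supported in $U$.

{\rm(b)} The space $\Pf(M)$ is a line of even forms. For
$0\ne Z\in\Pf(M)$ we have $Z[K]\neq0$ if and only if $\Pp_K$ is
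invertible, and then $Z_K=Z[K]\,e^{\Gg}$.

{\rm(c)} If $\Pp_K$ is invertible, then
\begin{equation}\label{e:fred}
\big(Z[K']/Z[K]\big)^2=\fd(\Pp_{K'}\Pp_K^{-1}),
\end{equation}
where $\fd$ is the Fredholm determinant. For neutral $K$ and $K'$ we
have $Z[K']/Z[K]=\fd((P+K')(P+K)^{-1})$.
\end{lem}

\begin{proof}
Skew perturbations of finite rank do not change the parity of the
kernel. Choose smooth sources $f_1,\dots,f_{2k}$ in $U$ which are dual
to a basis of $\ker\Pp_K$. The insertion
$K'=\epsilon\sum f_{2i-1}\w f_{2i}$ is nondegenerate on this kernel, so
it satisfies (a) for small $\epsilon\ne0$.

If $\Pp_K$ is invertible, then \eqref{e:SD} determines $Z_K$
recursively from $Z[K]$, and $e^\Gg$ is a solution. If $\Pp_K\f=0$ with
$\f\neq0$, then $\f\w Z_K=0$, which forces $Z[K]=0$. This proves (b).

Along a path of insertions, (b) gives
$(\log Z[K])^{\cdot}=\Gg(\dot K)=\frac12\Tr(\dot\Pp_K\Pp_K^{-1})$. For
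neutral $K$ this equals $\Tr(\dot K(P+K)^{-1})$. Now (c) follows by
integration.
\end{proof}

The function $Z[K]$ is a polynomial on every finite dimensional space
of insertions. Hence finitely many invertibility conditions can be met
simultaneously, provided that each of them can be met.

The wedge product identifies $\Pf(M)\otimes\Pf(M')$ with
$\Pf(M\sqcup M')$. This is an isometry for Quillen's norm \cite{Qu},
\[
\|Z\|=|Z(f_1\w\dots\w f_{2k})|\cdot\zd(P^*P)^{-1/2}.
\]
Here the $f_i$ are the metric duals of an orthonormal basis of
$\ker\Pp$, and zero eigenvalues are omitted from the determinant.

\section{Variation of the spectral invariants}\label{three}

In this section we vary the modulus and the phase of the determinant in
two ways: by changing a neutral insertion, and by a rotation.

Suppose that a first order operator $A$ has the same form on two
disjoint copies of a collar $(-\epsilon,\epsilon)_u\times\Sigma$. We
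regard a section over the two collars as a pair of sections, and we put
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let
$\theta(u)$ be a smooth function, equal to $0$ for $u\le-\epsilon/2$
and to $1$ for $u\ge\epsilon/2$. The \emph{rotation} of $A$ is
\[
A_t=A+t\,\sigma(d\theta)J,
\]
where $\sigma(d\theta)=[A,\theta]$. It is self-adjoint if $A$ is. On
the collars we have $A_t=e^{-t\theta J}Ae^{t\theta J}$, so $A_t$ is
diagonal in a suitable gauge. We call this the \emph{diagonal gauge}.
Multiplication by $e^{t\theta J}$ for $u<0$ and by
$e^{t(\theta-1)J}$ for $u>0$ turns $A_t$ into the operator $A$ with the
transmission condition
\begin{equation}\label{e:trans}
\f(0-)=e^{tJ}\f(0+).
\end{equation}
For $t=\pi/2$ this is the operator on the manifold which has been cut
along both copies of $\Sigma$ and glued back crosswise. One of the two
gluings carries the sign $-1$. Our hypersurfaces will separate, so we
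can remove this sign by changing the sign of the sections on one piece.

We use finite propagation speed as in \cite{CGT}. If two of our
self-adjoint operators agree within distance $\delta$ of a compact set,
then their functions $A^je^{-sA^2}$, cut off to this set, differ by
$O(e^{-c\delta^2/s})$ in trace norm. The insertions below either lie
outside the region in question, or act along the slices of a cylinder.
In the second case the distance is measured along the axis. Since $J$
is off-diagonal, it follows that
\begin{equation}\label{e:loc}
\Tr\big(\chi\,\dot A_t\,A_t^je^{-sA_t^2}\big)=O(s^\infty)
\qquad\text{as }s\to0,
\end{equation}
for a compactly supported cutoff $\chi$ which is the same on both
collars.

Now let $Q=P_t+K$ on a closed manifold, where $K$ is neutral and
supported off the collars. We allow the case where there is no
rotation. Let either $K$ or $t$ depend on a parameter, and put
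\[
q(s)=\Tr\big(\dot QQ^*e^{-sQQ^*}\big),\qquad
\Theta=\int_0^\infty q(s)\,ds .
\]

\begin{lem}\label{l:mod}
The function $q(s)$ is bounded as $s\to0$. If $Q$ is invertible, then
\[
\big(\log\zd(Q^*Q)^{1/2}\big)^{\cdot}=\Re\Theta,\qquad
\Theta=\Tr(\dot QQ^{-1}).
\]
If $t$ varies, the last trace means the integral of the fibrewise trace
of $\dot Q Q^{-1}$ in the diagonal gauge. It involves only the
off-diagonal blocks of $Q^{-1}$ over the collars, and these have smooth
kernels.
\end{lem}

\begin{proof}
If $K$ varies, then $\dot QQ^*$ is smoothing and of finite rank. If $t$
varies, then $q(s)=O(s^\infty)$, by the argument which gave
\eqref{e:loc}. The derivative of $\Tr e^{-sQ^*Q}$ is $-2s\Re q(s)$.
Therefore the $\zeta$-function is regular at $0$, the constant term of
the heat trace does not vary, and the first formula holds. For the
second one, use $Q^{-1}=\int_0^\infty Q^*e^{-sQQ^*}ds$. The
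off-diagonal blocks of the integrand, with all their derivatives, are
$O(s^\infty)$ on compact subsets of the collars.
\end{proof}

We turn to the phase in the chiral case. Let $\Gamma$ be $+1$ on $E$
and $-1$ on $F$. We fix the orientation conventions so that, on a
product piece $I_v\times M$ of a $(d+1)$-manifold,
\[
\DD=i\Gamma\partial_v+\begin{pmatrix}0&P^*\\P&0\end{pmatrix}.
\]
At a boundary, $v$ points outwards. Let $\widehat W$ be closed or have
cylindrical ends. We consider the operators $A$ which arise from $\DD$
by the following two modifications.
\begin{enumerate}
\item[(i)] On product pieces we add terms $a(v)\tilde K$. Here $a$ is a
cutoff function, $K$ is neutral, and
$\tilde K=\left(\begin{smallmatrix}0&K^*\\K&0\end{smallmatrix}\right)$.
\item[(ii)] We perform a rotation. Its hypersurface is either a slice
$\{v\}\times M$, or its collars avoid the supports of the insertions
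and are invariant under translation in $v$ on the ends and wherever
$a\neq0$.
\end{enumerate}
Far out on the ends we require that
\[
A=i\Gamma\partial_v+B,\qquad
B=\begin{pmatrix}0&Q^*\\Q&0\end{pmatrix},
\]
with $Q$ independent of $v$. Let $\chi_R(v)$ be $1$ for $v\le R$ and
$0$ for $v\ge R+1$. For a path of such operators, in which either the
insertions or the angle vary, we put
\[
e(s)=\lim_{R\to\infty}\Tr(\chi_RAe^{-sA^2}),\qquad
\vartheta(s)=\lim_{R\to\infty}\Tr(\chi_R\dot Ae^{-sA^2}).
\]
On the full cylinder we have $A^2=-\partial_v^2+B^2$, and $B$ and
$\dot B$ anticommute with $\Gamma$. So both traces vanish there, and
the limits exist by finite propagation speed. If $Q$ is invertible, we
define
\[
\eta(A)=\frac1{\sqrt\pi}\int_0^\infty s^{-1/2}e(s)\,ds,\qquad
\xi(A)=\tfrac12\big(\eta(A)+\dim\ker_{L^2}A\big).
\]

The next result is a trace defect computation of the kind found in
\cite{Me,Mu,DF}. We give the proof because our operators are not
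differential operators on a manifold.

\begin{prop}\label{p:eta}
If $Q$ is invertible, the integral defining $\eta(A)$ converges. Along
a path on which $Q$ stays invertible, $e^{-2\pi i\xi(A)}$ is
differentiable and
\[
\big(\log e^{-2\pi i\xi(A)}\big)^{\cdot}=i\Im\Theta .
\]
In particular, $\xi(A)$ is constant modulo $\mathbb Z$ if $A$ does not
vary far out on the ends.
\end{prop}

\begin{proof}
We first show, without assuming that $Q$ is invertible, that
\begin{equation}\label{e:defect}
\dot e(s)=2\sqrt s\,\partial_s\big(\sqrt s\,\vartheta(s)\big)
-\sqrt{s/\pi}\;\Im q(s).
\end{equation}
Write $X_s=e^{-sA^2}$. By Duhamel's formula,
\[
(AX_s)^{\cdot}=\dot AX_s-\int_0^s\sum_{j=1,2}L_j\dot AN_j\,dr,
\qquad L_j=A^jX_r,\quad N_j=A^{2-j}X_{s-r}.
\]
We multiply by $\chi_R$, which commutes with $\dot A$, and move $N_j$
around the trace. This gives
\[
\Tr(\chi_RAX_s)^{\cdot}=(1+2s\partial_s)\Tr(\chi_R\dot AX_s)
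-\int_0^s\sum_j\Tr\big([N_j,\chi_R]L_j\dot A\big)\,dr .
\]
The commutators have Gaussian decay away from $v=R$. As $R\to\infty$,
the last trace therefore converges to the same expression on the full
cylinder. For convolution operators in $v$, with Fourier transforms
$N(\lambda)$ and $L(\lambda)$, we have
\[
\Tr([N,\chi_R]L)=\frac{i}{2\pi}\int\Tr\big(N'(\lambda)L(\lambda)\big)\,
d\lambda ,
\]
because $\int(\chi_R(v-x)-\chi_R(v))\,dv=x$. In our case
$A(\lambda)=B-\lambda\Gamma$ and $A(\lambda)^2=\lambda^2+B^2$. An
operator which anticommutes with $\Gamma$ has trace zero. So the only
contribution comes from the summand $-\Gamma X_{s-r}$ of $N_1'$, and it
equals
\[
-\frac i{2\pi}\sqrt{\frac\pi s}\,\Tr\big(\Gamma Be^{-sB^2}\dot B\big)
=\frac1{\sqrt{\pi s}}\,\Im q(s).
\]
Integration over $r$ proves \eqref{e:defect}.

\emph{Small time.} We claim that $\vartheta(s)=O(\sqrt s)$. The far
part of the ends contributes $O(s^\infty)$, by comparison with the full
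cylinder. If the angle varies, the rest is $O(s^\infty)$ by
\eqref{e:loc}. If an insertion varies, we may work on
$\mathbb R\times M$. Let $A_0$ be the translation invariant operator
without the insertion. Its heat operator commutes with $\Gamma$, so it
contributes nothing to $\vartheta$. Since $\tilde K$ anticommutes with
$\Gamma$, the difference $A^2-A_0^2$ contains no derivative in $v$. It
is a bounded function of $v$ with values in the smoothing operators of
bounded rank on $M$. Duhamel's formula now bounds the trace by
$Cs\cdot s^{-1/2}$ per unit length, which proves the claim.

For $A=\DD$ we have $e(s)=O(\sqrt s)$ by \cite{BF}. We integrate
\eqref{e:defect} along a path which first switches on the insertions
and then the rotation. This shows that the integral defining $\eta(A)$
converges at $s=0$ in general.

\emph{Large time.} If $Q$ is invertible, the spectrum of $A$ is
discrete near $0$ and the eigensections decay exponentially. Choose a
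small $\delta>0$ such that $\pm\delta$ are not eigenvalues. Locally in
the parameter, the eigenvalues in $(-\delta,\delta)$ contribute to
$\xi$ a constant modulo $\mathbb Z$. Their contributions to $e$ and
$\vartheta$ satisfy \eqref{e:defect} without the last term. We subtract
these contributions. What remains of $e(s)$ and $\vartheta(s)$ is
$O(e^{-cs})$, locally uniformly in the parameter. Indeed, the region
$v\le s$ contributes $O(se^{-\delta^2s})$. The region $v\ge s$
contributes $O(e^{-cs})$, by comparison with the full cylinder and by
the decay of the eigensections.

Finally we multiply \eqref{e:defect} by $(\pi s)^{-1/2}$ and integrate
over $s$. The total derivative gives zero. Hence, apart from the small
eigenvalues, $\dot\eta=-\pi^{-1}\Im\Theta$.
\end{proof}

Formula \eqref{e:defect}, without its last term, also holds for a
self-adjoint operator $A=P_t+K$ on a closed $d$-manifold. In this case
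$\vartheta(s)=O(1)$. Therefore $\eta_A(0)$ is constant, except for
jumps by $\pm2$ when an eigenvalue crosses zero.

\section{The determinant of a closed manifold}\label{four}

In this section we choose a vector in $\Pf(M)$ for every closed $M$,
and we find how this vector behaves when the gluing is changed. Let
$\partial X_1=\partial X_2=Y$ and
$\partial X_1'=\partial X_2'=\ov Y$. Put
\[
M_0=(X_1\cup X_1')\sqcup(X_2\cup X_2'),\qquad
M_1=(X_1\cup X_2')\sqcup(X_2\cup X_1').
\]
The manifold $M_0$ contains two copies of a collar of $Y$, so we can
form the rotations $P_t$ and $\Pp_t$. Since $P_t$ has the same index as
$P$, Section \ref{two} applies to it and gives a line $\Pf_t$. We write
$\Pp_{t,K}$ for $(\Pp_t)_K$.

\begin{prop}\label{p:Z}
Under the hypotheses of Theorem \ref{t:A} or Theorem \ref{t:B}, there
are nonzero vectors $Z(M)\in\Pf(M)$ with the following properties.
\begin{enumerate}
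\item[(a)] They are natural, and $Z(M\sqcup M')=Z(M)\w Z(M')$. The
number $Z(M)[0]$ is the partition function described in the theorem.
\item[(b)] There are nonzero vectors $Z_t\in\Pf_t$, $0\le t\le\pi/2$,
such that
\begin{equation}\label{e:rot}
\frac{d}{dt}\log Z_t[K]=\tfrac12\Tr\big(\dot\Pp_t\,\Pp_{t,K}^{-1}\big)
\end{equation}
whenever $K$ is supported off the collars and $\Pp_{t,K}$ is
invertible. The trace is understood as in Lemma \ref{l:mod}.
\item[(c)] We have $Z_0=Z(M_0)$. Moreover $Z_{\pi/2}[K]=Z(M_1)[K]$ if
$K$ is a sum of insertions, each supported off the collars in one of
the four pieces.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to check \eqref{e:rot} near each $t$ for a single $K$.
Indeed, by \eqref{e:fred}, passing from $K$ to $K'$ changes both sides
by $\frac12\Tr(\dot\Pp_t(\Pp_{t,K'}^{-1}-\Pp_{t,K}^{-1}))$. For neutral
$K$, the blocks of $P$ and $P^t$ contribute equally, so the right side
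of \eqref{e:rot} is $\Theta$. If $P_t$ has index zero, unique
continuation provides a neutral $K$ off the collars for which $P_t+K$
is invertible. If $P_t$ is self-adjoint, we can take $K$ self-adjoint.

\medskip\noindent\emph{The self-adjoint case.} We define $Z(M)$ by
$Z(M)[K]=\zd(P+K)$, where $K$ is neutral and self-adjoint and $P+K$ is
invertible. We have to show that this agrees with Lemma
\ref{l:line}(c) for two choices $K$ and $K'$. The moduli agree by Lemma
\ref{l:mod}, applied along a path of neutral insertions. Such a path
exists, because the complement of a complex hypersurface is connected.

To compare the phases, we use the straight path from $K$ to $K'$. The
constant term of the heat trace does not vary along it. By the last
observation of Section \ref{three}, the phase in \eqref{e:det} changes
exactly by a factor $-1$ for each eigenvalue which crosses zero. The
Fredholm determinant is a real polynomial in the parameter. Its order
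of vanishing at a point is the sum of the orders of the analytic
eigenvalue branches which vanish there. So it changes sign in the same
way.

The same definition, applied to $P_t$, gives $Z_t$. The phase of
$\zd(P_t+K)$ is locally constant in $t$, and $\Theta$ is real. Thus
Lemma \ref{l:mod} gives (b). Statements (a) and (c) hold because $\zd$
is multiplicative for direct sums and invariant under unitary
equivalence.

\medskip\noindent\emph{The chiral case, Step I.} Let $M=\partial W$.
Then $P$ has index zero. Choose a neutral $K$ such that $P+K$ is
invertible. Let $A=\DD+a(v)\tilde K$ on $\widehat W$, where $a$ is
supported on the end and equals $1$ for large $v$. We claim that
$\xi(A)$ modulo $\mathbb Z$ depends only on $M$ and $K$.

Let $W'$, $A'$ be a second choice. After the substitution $v\mapsto-v$
and conjugation by $\Gamma$, the operator $-A'$ takes the form
$i\Gamma\partial_v+B$ on an end $v\to-\infty$. We rotate
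$A\oplus(-A')$ along two slices which lie far out on the two ends. By
Proposition \ref{p:eta}, this does not change $\xi$ modulo $\mathbb Z$.
At the angle $\pi/2$ we obtain two operators. One is the translation
invariant operator on $\mathbb R\times M$, for which $\xi=0$. The other
is $\DD+\tilde a(v)\tilde K$ on the closed manifold $W\cup_M(-W')$,
with $\tilde a$ supported on the neck. (The spinor bundles of $W$ and
$-W'$ are glued by Clifford multiplication with the normal. This
differs from $\Gamma$ only by constant phases, which can be absorbed on
$W'$.) By Proposition \ref{p:eta} we may remove the insertion.
Therefore
\[
\xi(A)-\xi(A')\equiv\xi\big(W\cup_M(-W')\big)\equiv0\pmod{\mathbb Z},
\]
which proves the claim. Now we put
\begin{equation}\label{e:defZ}
Z(M)[K]=\zd\big((P+K)^*(P+K)\big)^{1/2}\,e^{-2\pi i\xi(A)} .
\end{equation}
By Lemma \ref{l:mod} and Proposition \ref{p:eta}, the logarithmic
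derivative of the right side with respect to $K$ is
$\Tr(\dot K(P+K)^{-1})$. So \eqref{e:defZ} defines a vector in $\Pf(M)$
which does not depend on $K$. It is natural and multiplicative on
null-bordant manifolds. If we let $K$ map $\ker P$ isometrically onto
$\ker P^*$, we see that $\|Z(M)\|=1$.

\medskip\noindent\emph{Step II.} We extend $Z$ to all closed manifolds.
Consider the pairs $(M,z)$, where $z\in\Pf(M)$ is a unit vector. We
call $(M,z)$ and $(M',z')$ equivalent if
\[
(M\sqcup N,\,z\w Z(N))\cong(M'\sqcup N',\,z'\w Z(N'))
\]
for some null-bordant $N$ and $N'$. All vectors are even, so the
classes form a commutative monoid $\mathcal A$. It is a group: the
inverse of $(M,z)$ is $(-M,z')$, where $z\w z'=Z(M\sqcup-M)$. The
homomorphism $U(1)\to\mathcal A$, $\lambda\mapsto(\emptyset,\lambda)$,
is injective by the naturality in Step I. Since $U(1)$ is divisible, it
has a left inverse $\nu:\mathcal A\to U(1)$. We put
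\[
Z(M)=\nu(M,z)^{-1}z .
\]
This does not depend on $z$, it extends the definition of Step I, and
it satisfies (a).

\medskip\noindent\emph{Step III.} We construct $Z_t$. By
multiplicativity we may add closed components to the four pieces, and
divide by their vectors afterwards. So we may assume that the closed
spin $G$-manifolds $X_i\cup(-X_1)$ and $X_1\cup X_j'$ bound. Let $U_i$
and $U_j'$ be null-bordisms, with corners along $Y$. Gluing them along
the face $\Sigma=X_1$, we obtain manifolds
\[
W_{ij}=U_i\cup_\Sigma U_j',\qquad \partial W_{ij}=X_i\cup X_j' .
\]
We first choose a metric and a connection on a collar of $\Sigma$,
which near the boundary are the products of the given ones with an
interval. Then we extend them over each $U_i$ and $U_j'$, again as
products near the boundary. The manifold
$\widehat W_{11}\sqcup\widehat W_{22}$ now contains two copies of a
collar of the complete hypersurface $\widehat\Sigma$. On the ends these
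are the products of the collars of $Y$ with a half-line.

Let $A_t$ be the rotation of $\DD+a(v)\tilde K$ along $\widehat\Sigma$.
Its operator on the ends is $Q=P_t+K$. We define $Z_t[K]$ by
\eqref{e:defZ}, with $P_t$ and $A_t$ in place of $P$ and $A$. As in
Step I, this gives a vector which does not depend on $K$. Lemma
\ref{l:mod} and Proposition \ref{p:eta} show that
$\frac d{dt}\log Z_t[K]=\Theta$, and (b) follows. At $t=\pi/2$ the
operators are unitarily equivalent to those of $M_1$ and of
$\widehat W_{12}\sqcup\widehat W_{21}$. Off the collars, the
equivalence on $M_1$ is a change of sign on one piece, and this fixes
the insertions allowed in (c). This proves (c).
\end{proof}

The estimates of Section \ref{three} are locally uniform in the metric
and the connection. Hence $Z(M)[K]$ depends continuously on these data.
For a manifold which does not bound, this follows by adding a fixed
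manifold of the opposite bordism class.

\section{Fock spaces and Cauchy data spaces}\label{five}

In this section we attach a Fock space to a germ, and a vector in it to
a manifold with boundary. Near $Y$ we write
$\Pp=\sigma\partial_u+\cdots$, where $u$ is the signed distance to $Y$.
For $\partial X=Y$, Green's formula reads
\begin{equation}\label{e:green}
\langle\Pp\f,\psi\rangle_X+\langle\Pp\psi,\f\rangle_X=b(\f,\psi),
\qquad b(\f,\psi)=\int_Y\langle\sigma\f,\psi\rangle .
\end{equation}
The form $b$ is symmetric and nondegenerate on $L^2(Y,S)$.

We recall the properties of the Calder\'on projection (see \cite{See}
and \cite[Ch.~12]{BW}). Let $K$ be supported away from $Y$, and let
$\Pp_K$ have an inverse $\Gg$ on the closed manifold $X\cup_YX'$. For
$h\in L^2(Y,S)$, the field $\Gg(\delta_Y\sigma h)$ lies in $L^2$ and
depends continuously on $h$. It solves the homogeneous equation on both
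sides of $Y$, and it jumps by $h$ across $Y$. The operator
\begin{equation}\label{e:cald}
\Pi h=-\Gg(\delta_Y\sigma h)\big|_{u=0-}
\end{equation}
is a pseudodifferential projection of order zero. Its range and its
kernel are the Cauchy data spaces of $X$ and $X'$. Each element of
these spaces is the boundary value of a unique solution, with which we
identify it. The solution lies in $H^1$ if the boundary value lies in
$H^{1/2}$. Insertions change $\Gg$ by a smoothing operator, so they do
not affect these statements.

A \emph{capping} of $Y$ consists of manifolds $C$ and $C'$, with
$\partial C=Y$ and $\partial C'=\ov Y$, and of insertions $K_C$ and
$K_{C'}$ in their interiors, such that $\Pp_{K_C+K_{C'}}$ is invertible
on $C\cup C'$. Every bounding germ has a capping, by Lemma
\ref{l:line}(a) and unique continuation. Exchanging the two caps gives
a capping of $\ov Y$. We fix a capping. We write $\Gg_0$ for the
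inverse, $\Pi_0$ for the projection \eqref{e:cald}, and
\[
z_0=Z(C\cup C')[K_C+K_{C'}]\neq0 .
\]
Let $V_-$ and $V_+$ be the Cauchy data spaces of $C$ and $C'$. Then
$L^2(Y,S)=V_-\oplus V_+$, and we write $h=h_-+h_+$ accordingly. Both
summands are isotropic for $b$, by \eqref{e:green}. We define a skew
form $\beta$ which vanishes on each summand by
\[
\beta(v,w)=-\beta(w,v)=b(v,w),\qquad v\in V_+,\ w\in V_- .
\]
It does not change when $Y$ is replaced by $\ov Y$. For
$h\in L^2(Y,S)$, the symbol $\iota_h$ denotes contraction with
$\beta(h,\cdot)$.

The form $\beta$ is a perfect pairing of $V_+$ with $V_-$. With respect
to the $L^2$ products it is given by an invertible operator
$\mathsf b:V_+\to\ov{V_-}$. We give $V_+$ and $V_-$ the equivalent
norms $\||\mathsf b|^{1/2}v\|$ and $\||\mathsf b^*|^{1/2}\bar w\|$,
which are dual to each other. Let
\[
\Hh(Y)=\Lambda V_+,\qquad \Hh(\ov Y)=\Lambda V_-
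\]
be the Hilbert completions of the exterior algebras. Let $c$ be the
even functional on $\Lambda(V_+\oplus V_-)$ determined by
\begin{equation}\label{e:c}
c(1)=1,\qquad c(h\w\omega)=c(\iota_h\omega).
\end{equation}
It extends to a perfect pairing of the two Hilbert spaces. The pairing
required in (S1) will be $z_0^{-1}c(\omega\w\omega')$.

We use the following facts about Fock spaces (compare
\cite[Ch.~10,~12]{PS}). The operators $h\w$ and $\iota_h$ are bounded.
If $a$ is of trace class, then
$\|\Lambda(1+a)\|\le e^{\|a\|_1}$. If $\tau\in\Lambda^2V_+$ is of trace
class, then multiplication by $e^\tau$ is bounded and invertible.
Finally, let $\tau\in\Lambda^2V_+$ and $\tau'\in\Lambda^2V_-$ be of
trace class, and put $Tw=\iota_w\tau$ and $T'v=\iota_v\tau'$. Then
\begin{equation}\label{e:pf}
c\big(e^\tau\w e^{\tau'}\big)^2=\fd(1-T'T).
\end{equation}

An element of $V_+$ is a field on $C'$, and hence a $1$-form on
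$\Oo(C')$. The resulting map from $\Oo(C')$ to the dual of $V_+$ has
dense range. So $\Hh(Y)$ embeds into the space of forms on $\Oo(C')$.
For $\partial X=Y$, we define a form on $\Oo(X)\oplus\Oo(C')$ by
\begin{equation}\label{e:Psi}
\Psi_X=Z(X\cup C')_{K_{C'}}\w e^{-\Gg_0},
\end{equation}
where $\Gg_0$ is restricted to $\Oo(C')$ and extended by zero to
$\Oo(X)$.

\begin{prop}\label{p:ward}
{\rm(a)} For every $o\in\Lambda\Oo(X)$ we have $\Psi_X(o)\in\Hh(Y)$.

{\rm(b)} For every $\f\in H^1(X,S)$ with boundary value $h$,
\begin{equation}\label{e:ward}
\iota_{\Pp\f}\Psi_X-\f\w\Psi_X=(h_+\w{}-\iota_{h_-})\Psi_X .
\end{equation}

{\rm(c)} Let $K$ be an insertion in the interior of $X$ such that
$\Pp_{K+K_{C'}}$ is invertible on $X\cup C'$. Then
$\Psi_X(e^K)=ze^\tau$, where $z\ne0$ and $\tau$ has a smooth kernel.
The Cauchy data space of $\Pp_K$ on $X$ is the graph of the operator
$T:V_-\to V_+$, $Tw=\iota_w\tau$.

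{\rm(d)} We have $\Psi_C(e^{K_C})=z_0\cdot1$, and the vectors
$\Psi_C(o)$ are dense in $\Hh(Y)$.
\end{prop}

\begin{proof}
Suppose that a solution of $\Pp_{K_{C'}}\f=0$ on $X\cup C'$ vanishes on
$X$. Extended by zero over $C$, it becomes a solution on $C\cup C'$, so
it is zero. By Lemma \ref{l:line}(a), insertions $K$ as in (c)
therefore exist. Let $\Gg$ be the corresponding inverse. Lemma
\ref{l:line}(b) gives
\[
\Psi_X(e^K\w\cdot\,)=z\,e^{\Gg-\Gg_0}.
\]
For $f\in\Oo(X)$, the restriction of $\Gg f$ to $C'$ lies in $V_+$. The
operators inverted by $\Gg$ and $\Gg_0$ agree on a neighborhood of
$C'$. Hence $\Gg-\Gg_0$ has a smooth kernel on $C'\times C'$, up to the
boundary, and this kernel solves the homogeneous equation in both
variables. It is thus an element $\tau\in\Lambda^2V_+$ of trace class.
Writing $o=e^K\w e^{-K}\w o$, we see that $\Psi_X(o)$ is a finite sum
of vectors $v_1\w\dots\w v_j\w e^\tau$. This proves (a) and the first
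statement of (c).

For (b), we extend $\f$ by a field $\f'\in H^1(C',S)$, and we put
$f'=\Pp_{K_{C'}}\f'\in\Oo(C')$. The field $\Gg_0f'$ equals $h_-$ on $C$
and $\f'-h_+$ on $C'$, since these two fields agree on $Y$ and solve
the correct equations. So $\iota_{f'}\Gg_0=\f'-h_+$. We insert
$Z(X\cup C')_{K_{C'}}=\Psi_X\w e^{\Gg_0}$ into \eqref{e:SD} and obtain
\[
\iota_{\Pp\f}\Psi_X+\iota_{f'}\Psi_X+(\f'-h_+)\w\Psi_X
=(\f+\f')\w\Psi_X .
\]
For $v\in V_+$, Green's formula on $C'$ gives
$\langle f',v\rangle=-b(h,v)=\beta(h_-,v)$. So $\iota_{f'}$ acts on
$\Psi_X$ as $\iota_{h_-}$, and (b) follows.

If $\Pp_K\f=0$ on $X$, then (b) gives
$(h_+\w{}-\iota_{h_-})e^\tau=0$, that is, $h_+=Th_-$. The Cauchy data
space of $X$ is complementary to $V_+$, so it is the whole graph of
$T$. This completes (c).

For $X=C$ and $K=K_C$ we have $\tau=0$ and $z=z_0$. The vector
$\Psi_C(e^{K_C}\w f_1\w\dots\w f_j)$ equals
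$\pm z_0\,\Gg_0f_1\w\dots\w\Gg_0f_j$ plus terms of the same kind of
lower degree. Here the fields $\Gg_0f_i$ are restricted to $C'$. These
restrictions are dense in $V_+$, because Green's formula gives
$b(\Gg_0f,w)=\langle f,w\rangle_C$ for $f\in\Oo(C)$ and $w\in V_-$.
This proves (d).
\end{proof}

\section{The sewing formula}\label{six}

Let $\partial X=Y$ and $\partial X'=\ov Y$. We apply $c$ to the Fock
space variables of $\Psi_X\w\Psi_{X'}$, with the usual signs of the
exterior algebra. The result is a form on
$\Oo(X)\oplus\Oo(X')=\Oo(X\cup X')$. Everything else will follow from
its computation.

\begin{thm}\label{t:sew}
We have $c(\Psi_X\w\Psi_{X'})=z_0\,Z(X\cup X')$.
\end{thm}

\begin{proof}
By multiplicativity we may assume that $X$, $X'$ and the caps have no
closed components.

\medskip\noindent\emph{Step I: the two sides are proportional.} Let
$\f\in H^1(X\cup X',S)$, and let $h$ be its restriction to $Y$. For
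$X'$, formula \eqref{e:ward} holds with $h_+$ and $h_-$ exchanged. We
add the two formulas and find
\[
(\iota_{\Pp\f}-\f\w{})(\Psi_X\w\Psi_{X'})
=(h\w{}-\iota_h)(\Psi_X\w\Psi_{X'}).
\]
By \eqref{e:c}, the functional $c$ annihilates the right side. So
$c(\Psi_X\w\Psi_{X'})$ lies in $\Pf(X\cup X')$.

The theorem therefore holds for $X'=C'$. Indeed, evaluate both sides on
$e^K\w e^{K_{C'}}$, with $K$ as in Proposition \ref{p:ward}(c). By
parts (c) and (d) of that proposition, both values are $z_0z\neq0$. By
symmetry, the theorem also holds for $X=C$.

\medskip\noindent\emph{Step II: rotation.} We apply Proposition
\ref{p:Z} to
\[
X_1=X,\qquad X_2=C,\qquad X_1'=C',\qquad X_2'=X' .
\]
The collars are chosen to avoid the supports of $K_C$ and $K_{C'}$. Put
$L=X\sqcup C$ and $R=C'\sqcup X'$, and give $Y\sqcup Y$ two copies of
our capping. In this step $V_\pm$, $\Gg_0$, $\Pi_0$ and $c$ refer to
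the doubled capping. The matrix $e^{tJ}$ preserves $V_+$, $V_-$, their
norms and $\beta$. We let it act on the Fock space variables of
$\Psi_R$, and we put
\[
\Phi_t=c\big(\Psi_L\w e^{tJ}\Psi_R\big).
\]
The computation of Step I shows that $\Phi_t$ solves \eqref{e:SD} for
the transmission condition \eqref{e:trans}. So $\Phi_t=\kappa(t)Z_t$
for a scalar $\kappa(t)$. We claim that $\kappa$ is constant.

Fix $t_0$. We choose insertions $K_L$ in $L$ and $K_R$ in $R$,
supported off the collars, with three properties. Proposition
\ref{p:ward}(c) applies to $(L,K_L)$, it applies to $(R,K_R)$, and
$\Pp_{t_0,K}$ is invertible for $K=K_L+K_R$. Each of these conditions
can be met, by Lemma \ref{l:line}(a) and unique continuation, so they
can be met together. Let $T:V_-\to V_+$ and $T':V_+\to V_-$ be the
operators which belong to $L$ and $R$, and put
$T_t'=e^{tJ}T'e^{-tJ}$. For $t$ near $t_0$ the graphs of $T$ and $T_t'$
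are complementary, because $\Pp_{t,K}$ is invertible. So
$N=(1-T'_tT)^{-1}$ exists. By \eqref{e:pf} we have $\Phi_t[K]\ne0$ and
\[
\frac d{dt}\log\Phi_t[K]=-\tfrac12\Tr\big([J,T_t']\,TN\big)
=-\tfrac12\Tr\big(J(N-1)\big)+\tfrac12\Tr\big(JTNT_t'\big).
\]
Let $\Pi$ be the projection onto the graph of $T$ along the graph of
$T'_t$. It sends $w+v\in V_-\oplus V_+$ to $(1+T)N(w-T_t'v)$. Its
diagonal blocks are therefore $N$ on $V_-$ and $-TNT'_t$ on $V_+$.
Hence
\begin{equation}\label{e:fock}
\frac d{dt}\log\Phi_t[K]=-\tfrac12\Tr\big(J(\Pi-\Pi_0)\big).
\end{equation}

Now let $\Gg$ be the inverse of $\Pp_{t,K}$, written over the collars
in the diagonal gauge. There $\Gg-\Gg_0$ has a smooth kernel $k(x,y)$,
which solves the homogeneous equation in both variables. It follows
that $\int\tr([\Pp,f]Jk(x,x))\,dx=0$ for every function $f(u)$ with
compact support in $(-\epsilon,\epsilon)$. In other words, the flux
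\[
I=\int_{\{u\}\times Y}\tr\big(\sigma Jk(y,y)\big)\,dy
\]
does not depend on $u$. Since $\Gg_0$ is diagonal and
$\dot\Pp_t=\theta'(u)\sigma J$, the right side of \eqref{e:rot} equals
$I/2$. On the other hand, $\Pi$ is given by \eqref{e:cald}. So
$\Pi-\Pi_0$ has the kernel $-k(y,y')\sigma(y')$, and
$\Tr(J(\Pi-\Pi_0))=-I$. Comparing with \eqref{e:fock}, we see that
$\Phi_t[K]$ and $Z_t[K]$ have the same logarithmic derivative near
$t_0$. This proves the claim.

\medskip\noindent\emph{Step III: the end points.} By Step I,
\[
\Phi_0=c(\Psi_X\w\Psi_{C'})\w c(\Psi_C\w\Psi_{X'})=z_0^2\,Z(M_0),
\]
so $\kappa=z_0^2$. Choose insertions $K_X$ in $X$ and $K_{X'}$ in $X'$,
off the collars, such that $K'=K_X+K_{X'}$ makes the operator on
$X\cup X'$ invertible. We evaluate $\Phi_{\pi/2}=z_0^2Z_{\pi/2}$ at the
insertion $K'+K_C+K_{C'}$. The matrix $J$ exchanges the two Fock
spaces, and its sign acts trivially on even vectors. Propositions
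\ref{p:ward}(d) and \ref{p:Z}(c) give
\[
c(\Psi_X\w\Psi_{X'})[K']\cdot z_0^2
=z_0^2\cdot Z(X\cup X')[K']\cdot z_0 .
\]
Since $Z(X\cup X')[K']\ne0$, the theorem follows from Step I.
\end{proof}

It remains to remove the dependence on the capping.

\begin{lem}\label{l:cap}
For any two cappings of $Y$ there is a unique bounded isomorphism
between their Fock spaces which preserves all the vectors $\Psi_X(o)$.
These isomorphisms are even, and they respect composition, the pairings
$z_0^{-1}c$ and tensor products.
\end{lem}

\begin{proof}
Uniqueness follows from Proposition \ref{p:ward}(d). By Theorem
\ref{t:sew}, the pairings among the vectors $\Psi_X(o)$ and
$\Psi_{X'}(o')$ do not depend on the capping. The compatibilities
follow from this and from the density of these vectors and of their
tensor products.

For existence, suppose first that only the cap $(C,K_C)$ is changed.
Then the space $V_+$ stays the same. By \eqref{e:Psi}, all vectors are
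multiplied by $e^{-\tau}$, where $\tau$ belongs to the new cap as in
Proposition \ref{p:ward}(c). The new space $V_-$ is the graph of the
smoothing operator $T$. The map $w\mapsto w+Tw$ preserves the pairing
with $V_+$, and it changes the $L^2$ product by an operator of trace
class. Hence the invertible operator $\mathsf b^*\mathsf b$ changes by
an operator of trace class, and so does its square root. So the old and
the new norm on $\Lambda V_+$ are equivalent, and multiplication by
$e^{-\tau}$ is the required isomorphism for $\Hh(Y)$. By Theorem
\ref{t:sew} and density, its inverse transpose is the required
isomorphism for $\Hh(\ov Y)$.

A change of $(C',K_{C'})$ is treated by symmetry. Given two arbitrary
cappings, we choose an insertion in $C$ which makes the operator
invertible with each of the two caps for $\ov Y$. Then we can pass from
one capping to the other in three such moves.
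\end{proof}

\begin{proof}[Proof of Theorems \ref{t:A} and \ref{t:B}]
We identify the Fock spaces of all cappings of $Y$ by Lemma
\ref{l:cap}, and we call the result $\Hh(Y)$. An isomorphism of germs
transports cappings, so $\Hh(Y)$ is natural. For a disjoint union we
use the union of two cappings. The exterior algebra, $c$ and $z_0$ are
all multiplicative, and we obtain (S1).

Put $\Psi(X)=\Psi_X(1)$. Proposition \ref{p:Z}(a) gives (S2) and the
partition function. By \eqref{e:ward}, the boundary value $h$ of any
solution annihilates $\Psi(X)$ through the Clifford action
$h_+\w{}-\iota_{h_-}$. The formula in the proof of Proposition
\ref{p:ward}(a), together with the remark at the end of Section
\ref{four}, shows that $\Psi(X)$ depends continuously on the data in
the interior of $X$.

To prove (S3), we attach to $X$ and $X'$ the caps $C_0'$ and $C_1'$ of
$Y_0$ and $Y_1$. We apply Theorem \ref{t:sew} to $X\cup C_0'$ and
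$X'\cup C_1'$, which meet along $Y$. We insert $e^{K_{C_0'}+K_{C_1'}}$,
restrict to the sources in the two caps, and multiply by the factors
$e^{-\Gg_0}$ of $Y_0$ and $Y_1$. By \eqref{e:Psi}, the left side
divided by $z_0$ becomes the contraction of $\Psi(X)\otimes\Psi(X')$.
The right side divided by $z_0$ becomes $\Psi(X\cup_YX')$. These two
vectors of $\Hh(Y_0\sqcup Y_1)$ agree as forms on
$\Oo(C_0')\oplus\Oo(C_1')$, so they are equal.
\end{proof}

\section{The fermions of the Standard Model}\label{seven}

We finish by checking the hypothesis of Theorem \ref{t:B} in the case
which motivates it. One generation of quarks and leptons is the
restriction of the representation
$\rho_+=\Lambda^2\mathbb C^5\oplus\ov{\mathbb C^5}$ of $SU(5)$ along
the usual homomorphism $SU(3)\times SU(2)\times U(1)\to SU(5)$. We take
$\rho_-=0$.

\begin{cor}\label{c:SM}
Let $d=4$, and let $G$ be $SU(5)$ or $SU(3)\times SU(2)\times U(1)$.
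The Weyl fermions in the representation $\rho_+$ define a symmetric
monoidal functor, with operators of trace class, on the category of all
Riemannian spin bordisms with $G$-connection between arbitrary germs.
Its partition function is the one described in Theorem \ref{t:B}.
\end{cor}

\begin{proof}
It is enough to treat $SU(5)$, since a functor can be pulled back along
a homomorphism of groups. For an $SU(5)$-connection, the Chern
character forms of $\rho_+$ vanish in degree two. In degree six, the
forms of $\Lambda^2\mathbb C^5$ and of $\ov{\mathbb C^5}$ cancel. So
the part of degree six of $\widehat A\w\operatorname{ch}(\rho_+)$
vanishes identically. By the index theorem of \cite{APS}, $\xi(W)$ is
then an integer whenever $W$ bounds. Every closed $W$ bounds, because
$\Omega_5^{\rm Spin}(BSU(5))=0$ \cite{GM}. Thus Theorem \ref{t:B}
applies. Finally, $BSU(5)$ is $3$-connected, so
$\Omega_3^{\rm Spin}(BSU(5))=\Omega_3^{\rm Spin}=0$, and every germ is
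bounding.
\end{proof}

\end{document}
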